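\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{prop}{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\GL}{\mathrm{GL}}
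\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\gr}{\mathrm{gr}}

\title{\bf Triple products and the $3$-adic sphere:\\ Non-vanishing with boundedly many exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ and $g$ be non-CM newforms of the same weight, with inverse characters and levels prime to $3$, which are not twists of each other. Suppose $a_3(f)=a_3(g)=0$. We prove that, in every weight, all but a bounded number of the newforms $h$ on $\Gamma_0(2)$ satisfy $L(\frac12,f\times g\times h)\neq0$ whenever the root number allows it. For $f$ of odd level we prove the same for $L(\frac12,\Ad f\times h)$. This gives the rank zero half of the minimalist conjecture, in a strong form, for these families of degree eight and six. The exceptional $h$ are shown to lie on a curve in a $3$-adic bidisc of Hecke eigenvalues, although $f$ and $g$ need not be ordinary and $h$ has arbitrary slope. The equation of the curve comes from a distribution on the $3$-adic unit sphere, whose one-dimensional projections are bounded by the Fourier coefficients of Rankin-Cohen brackets.
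\footnote{{\it 2020 Mathematics Subject Classification}: 11F67, 11F33, 11F85.}
\end{abstract}

\section{Introduction}

A self-dual $L$-function with root number $-1$ vanishes at the central point. The minimalist conjecture predicts that, in a natural family, almost all members with root number $+1$ do not. For the Hecke $L$-functions of newforms of growing weight, mollification gives a positive proportion [IS], [BF], and there are results of the same kind for Rankin-Selberg $L$-functions [WW]. Very recently Jin [Jin] proved that $L(\frac12,h)\neq0$ for {\it every} eigenform $h$ of level one and weight divisible by four. His argument is $2$-adic, and rests on the Nicolas-Serre description of modular forms mod $2$.

\medskip

\noindent In higher degree the published results are much weaker. For $\GL(3)\times\GL(2)$, first moments produce infinitely many nonzero central values [Li], [Kha]. For triple products one has infinitely many, or a number which is a fractional power of the size of the family; see [Rez], [FW], [Gua], [Hua]. In this paper we treat families of degree six and eight in which only one factor varies, and we bound the number of vanishing central values in each weight by a constant.

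\medskip

\noindent {\it The families}. Let $\cN_\kappa$ be the set of normalized newforms of even weight $\kappa$ on $\Gamma_0(2)$. It has $\kappa/12+O(1)$ elements. Throughout, $f$ and $g$ are cuspidal newforms satisfying the following conditions.

\begin{itemize}
\item They have the same weight $k\geq1$, and mutually inverse characters.
\item Neither has CM. That is, neither is its own twist by a nontrivial character.
\item Their levels are prime to $3$, and $a_3(f)=a_3(g)=0$.
\end{itemize}

\noindent All $L$-functions are normalized to have center $\frac12$.

\medskip

\noindent {\bf Theorem A}. {\it Suppose $g$ is not a twist of $f$. There is a constant $C=C(f,g)$ such that, for every $\kappa$,
$$
\#\{h\in\cN_\kappa:\ \varepsilon(f\times g\times h)=+1,\ L(\tfrac12,f\times g\times h)=0\}\leq C.
$$
If $f$ or $g$ has odd level, the root number is $+1$ for all $h$ of weight $\kappa\geq2k$.}

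\medskip

\noindent {\bf Theorem B}. {\it Suppose $f$ has odd level. There is a constant $C=C(f)$ such that, for every $\kappa$,
$$
\#\{h\in\cN_\kappa:\ \varepsilon(\Ad f\times h)=+1,\ L(\tfrac12,\Ad f\times h)=0\}\leq C.
$$}

\noindent For example, an elliptic curve $y^2=x^3+Ax+B$ with $A,B\in\Z$ and $A\equiv1$ (mod $3$) has good reduction at $3$ and $a_3=0$. Theorem A applies to any two such curves which have no CM and are not geometrically isogenous. Theorem B applies to $\mathrm{Sym}^2E\times h$, where $E$ is the curve $X_0(17)$. Weight one is allowed, so both theorems also cover odd tetrahedral, octahedral and icosahedral representations which are unramified at $3$ with traceless Frobenius. Since the bounds hold weight by weight, they give simultaneous non-vanishing for any finite number of pairs $(f,g)$.

\medskip

\noindent The condition $a_3=0$ is essential to the proof, and we obtain nothing without it. The level $2$ and the prime $3$ enter through one explicit computation (Lemma 2). We do not compute the constants $C$.

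\medskip

\noindent {\it A bidisc of eigenvalues}. The newforms on $\Gamma_0(2)$ fall into four {\it types}, according to the Atkin-Lehner sign $w_h$ and the weight mod $4$. Write $\kappa=2J+2$ and $\lambda_h(u)=a_u(h)/u^J$, and put
\begin{equation}\label{xh}
x_h=\big(-w_h\lambda_h(5)-6,\ -w_h\lambda_h(5)-\lambda_h(7)+2\big).
\end{equation}
We view $x_h$ in $\C_3^2$ through a fixed isomorphism $\C\simeq\C_3$. These points all lie in a closed bidisc $\X$, and within a type they are distinct. Both theorems come from the following more precise statement.

\medskip

\noindent {\bf Theorem C}. {\it In the setting of Theorem A or B, fix a type whose forms of weight $\kappa\geq 2k$ give root number $+1$. There is a nonzero rigid analytic function $\cL$ on $\X$ such that $\cL(x_h)=0$ for every $h$ of this type whose central value vanishes.}

\medskip

\noindent There is also an analytic function on $\X$ with value $J(J+1)$ at $x_h$. So the exceptional forms of a given weight lie on the intersection of a fixed curve with a curve moving in a compact family.

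\medskip

\noindent {\it The method}. The newforms on $\Gamma_0(2)$ correspond to Hecke eigenfunctions $F_h$ among the spherical harmonics. We regard $F_h$ as a continuous function on the $3$-adic sphere $Y$. Section 3 shows that the measures on $Y$ of a given type are generated by one element over two Hecke operators. Hence any locally analytic distribution $\mu$ on $Y$ gives an analytic function $x_h\mapsto\mu(F_h)$. The triple product periods define a linear form $\mu$ on locally polynomial functions, and the difficulty is to show that it is continuous.

\medskip

\noindent When $a_3=0$, the local components of $f$ and $g$ at $3$ are Weil representations for $\Q_3(i)$. Their tensor product therefore looks locally like a space of quaternionic theta series. This lets us express $\mu$, on any function of the form $v\mapsto\varphi(y\cdot v)$, through Fourier coefficients of Rankin-Cohen brackets of $f$ and $g$. These are $3$-adically bounded. Section 4 proves that a linear form all of whose one-dimensional projections are bounded in this way is a locally analytic distribution.

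\medskip

\noindent {\it Earlier work}. Section 3 plays the role that the theorem of Nicolas and Serre [NS] plays in [Jin], where Fourier coefficients of half-integral weight are controlled by two Hecke eigenvalues. Section 4 is in the spirit of the criterion of Amice-V\'elu and Vishik [AV], [Vis]. The local construction in Section 5 is the usual seesaw relating a product of two dihedral forms to two toric periods; compare [HK]. Loeffler [Loe] constructs $p$-adic $L$-functions on universal deformation spaces under a Panchishkin condition, which is not available here. In rank two, the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota [BKNO] shows that the Bloch-Kato condition varies analytically once a sign is fixed. This makes a statement like Theorem C plausible, but we use no Galois cohomology.

\section{Modular forms on the sphere}

This section fixes notation and recalls known results. We identify $\C$ with $\C_3$. Outside Sections 5 and 7, $|\cdot|$ is the $3$-adic absolute value, with $|3|=1/3$.

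\subsection{The $3$-adic sphere}

Let $B=\Q\langle\bi,\bj,\bk\rangle$ be Hamilton's quaternions, $N$ the norm, and $\cO$ the Hurwitz order. Conjugation on pure quaternions identifies $B^\times/\Q^\times$ with $\SO_3(\Q)$. Let $\Sph$ be the quadric $v_1^2+v_2^2+v_3^2=1$, and put
$$
Y=\Sph(\Z_3),\qquad e=(0,0,1)=\bk,\qquad K=\SO_3(\Z_3)=\cO_3^\times/\Z_3^\times\simeq\PGL_2(\Z_3).
$$
The group $K$ is transitive on $Y$. The stabilizer of $e$ is $H=E^\times/\Q_3^\times$, where $E=\Q_3(\bk)$ is the unramified quadratic extension. We need the finite groups
$$
\Gamma^0=\cO^\times/\{\pm1\}\simeq A_4,\qquad\Gamma=\SO_3(\Z)\simeq S_4,\qquad W=\Gamma\times\{\pm1\}.
$$
Reduction gives $\Gamma\simeq\SO_3(\F_3)\simeq\PGL_2(\F_3)$. Also $W/\Gamma^0\simeq(\Z/2)^2$, generated by $-1$ and the rotation $\varrho$ given by $1+\bk$. A {\it type} is a character $\eta$ of $W/\Gamma^0$.

\medskip

\noindent The set $\Sph(\F_3)$ consists of the six signed coordinate vectors. Thus $Y$ is a union of six residue discs, permuted transitively by $\Gamma^0$. Let $Y_1$ be the disc containing $e$. Its stabilizer $\Delta\subset W$ is the group of signed permutations of $(v_1,v_2)$, of order $8$.

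\begin{lem}
For $y,v\in Y$ we have $|1-y\cdot v|=|y-v|^2$. The $K$-orbits on $Y\times Y$ are the fibers of $(y,v)\mapsto y\cdot v$. The image of this map is the compact set
$$
\cZ=\{x\in\Z_3:\ 1-x^2\text{ is zero or has even valuation}\}.
$$
\end{lem}

\noindent {\it Proof}. We may take $y=e$. Then $(1-v_3)(1+v_3)=v_1^2+v_2^2$, which is the norm form of $E$. It has absolute value $\max(|v_1|,|v_2|)^2$, its nonzero values are the elements of even valuation, and $H$ is transitive on its fibers. If $v\in Y_1$, then $1+v_3$ is a unit. If $v\notin Y_1$, then $|1-v_3|=|e-v|=1$. All three claims follow. $\square$

\subsection{Locally polynomial functions}

Let $\cP=C^\infty(Y)\otimes\C_3[\Sph]$ be the space of locally polynomial functions on $Y$. Similarly let $\cQ=C^\infty(\cZ)\otimes\C_3[x]$, where $d/dx$ acts on the second factor. We give $\cP$ the $K\times\{\pm1\}$-invariant symmetric bilinear form $\langle\,,\rangle$ obtained by integrating the first factor over $Y$ and the second over $\Sph(\R)$, both with total mass one.

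\medskip

\noindent By Lemma 1, a $K$-invariant kernel on $Y\times Y$ is a function of $y\cdot v$, hence symmetric. So $C^\infty(Y)$ is an orthogonal sum of pairwise inequivalent irreducible representations $\sigma$ of $K$. The projector to $\sigma$ has kernel $\varphi_\sigma(y\cdot v)$, and the $\varphi_\sigma$ form a basis of $C^\infty(\cZ)$. Likewise $\C_3[\Sph]$ is the orthogonal sum of the spaces of harmonic polynomials of degree $J\geq0$. These have kernels $(2J+1)P_J(y\cdot v)$, where $P_J$ is the Legendre polynomial. Therefore
$$
\cP={\bigoplus}_{\tau=(\sigma,J)}\cP_\tau,
$$
the functions $\omega_\tau=\varphi_\sigma\otimes(2J+1)P_J$ form a basis of $\cQ$, and
\begin{equation}\label{repro}
\langle\omega_\tau(y\cdot\bullet),F\rangle=F(y)\qquad(F\in\cP_\tau,\ y\in Y).
\end{equation}
The element $-1\in W$ acts on $\cP_\tau$ by a sign, which is the parity of $\omega_\tau$.

\subsection{Hecke eigenfunctions}

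For $u\geq1$ prime to $6$, let $\cO(u)$ be the set of elements of norm $u$. As in [LPS], Hecke operators act on $\cP^{\Gamma^0}$ by
$$
(T_uF)(y)={\sum}_{\alpha\in\cO^\times\backslash\cO(u)}F(\alpha y\alpha^{-1}).
$$
They are self-adjoint, commute with $W$, and preserve each $\cP_\tau^{\Gamma^0}$.

\medskip

\noindent For a newform $h$ of weight $2J+2$ and trivial character, let $\pi_h$ be its automorphic representation, and keep the notation $\lambda_h(u)=a_u(h)/u^J$. By strong multiplicity one, the $\lambda_h$ with $h$ unramified outside $6$ are linearly independent functions on the integers prime to $6$.

\begin{df}
Let $\cF$ be the set of newforms $h$ of trivial character, of any even weight and any level $2\cdot3^n$ with $n\geq0$, such that $\pi_{h,3}^H\neq0$.
\end{df}

\noindent The space $\pi_{h,3}^H$ is then a line (see (c) in Section 5.1). So it lies in a single $K$-type $\sigma(h)$, and we put $\tau(h)=(\sigma(h),J)$. The set $\cF$ contains every $\cN_\kappa$, and $\sigma(h)$ is trivial exactly when $h$ has level $2$.

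\begin{prop}
The space $\cP^{\Gamma^0}$ has an orthogonal basis consisting of the constant $1$ and functions $F_h\in\cP_{\tau(h)}$, for $h\in\cF$. They satisfy $T_uF_h=\lambda_h(u)F_h$ and $\langle F_h,F_h\rangle\neq0$. The group $W$ acts on $F_h$ by a type $\eta_h$ with $\eta_h(\varrho)=-w_h$, where $w_h$ is the Atkin-Lehner sign at $2$.
\end{prop}

\noindent {\it Proof}. This is the usual description of locally algebraic functions on a definite adelic quotient; see [Eme], or Section 3.2 of [Sor]. Since $\cO$ has class number one, the automorphic forms on $B^\times$ mod center which are fixed by $\cO_\ell^\times$ for all $\ell\neq3$ are functions on $\Gamma^0\backslash(K\times\SO_3(\R))$. Those fixed by $H\times\SO_2(\R)$ form the space $\cP^{\Gamma^0}$. Each automorphic representation contributes at most a line. Among the characters only the trivial one contributes, as $N(E^\times)\supset\Z_3^\times$.

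By [JL], the other representations which contribute correspond bijectively to the $\pi_h$ with $h\in\cF$. The element $\varrho$ acts as a uniformizer of $B\otimes\Q_2$, hence by $-w_h$. Distinct eigenlines are orthogonal, and the form is non-degenerate on each $\cP_\tau^{\Gamma^0}$. $\square$

\medskip

\noindent We write $\cF_\eta$ for the set of $h\in\cF$ with $\eta_h=\eta$, and define $x_h$ by (\ref{xh}) for all $h\in\cF$. In level $2$ we have $\eta_h(-1)=(-1)^J$, so these are the four types of the introduction.

\section{A bidisc of eigenvalues}

\subsection{The Iwasawa algebra}

Let $K_1\subset K$ be the kernel of reduction mod $3$, a uniform pro-$3$ group. As an ordered basis we take the rotations $\gamma_1,\gamma_2,\gamma_3$ through the $3$-adic angle $-6$ in the planes $(v_1,v_3)$, $(v_2,v_3)$, $(v_1,v_2)$. With $\theta_i=-6s_i$, the map
$$
s=(s_1,s_2)\longmapsto\gamma_1^{s_1}\gamma_2^{s_2}e=(\sin\theta_1\cos\theta_2,\ \sin\theta_2,\ \cos\theta_1\cos\theta_2)
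$$
identifies $\Z_3^2$ with $Y_1$. It is a rigid analytic isomorphism from the closed unit bidisc to the disc $|v-e|\leq1/3$ in $\Sph$, and it divides distances by $3$. We have $\sin\theta_i\equiv-6s_i+36s_i^3\equiv3s_i$ (mod $27$) and $\cos\theta_i\equiv1$ (mod $9$). Hence, on $Y_1$,
\begin{equation}\label{coord}
s_i\equiv v_i/3\pmod 9\qquad(i=1,2).
\end{equation}

\noindent Put $b_i=\gamma_i-1$. Elements of $\Z_3[[K_1]]$ are series $\sum d_{\bn}b_1^{n_1}b_2^{n_2}b_3^{n_3}$ with $d_{\bn}\in\Z_3$. Fix
$$
r=3^{-1/5},
$$
and let $D_r$ be the completion of $\Z_3[[K_1]][\frac13]$ for the norm $\max|d_{\bn}|r^{n_1+n_2+n_3}$. We use two standard facts, in which $\xi_i$ is the symbol of $b_i$.

\begin{itemize}
\item For the augmentation filtration, $\gr\,\F_3[[K_1]]=\F_3[\xi_1,\xi_2,\xi_3]$ (Theorem 7.24 in [DDMS]).
\item $D_r$ is a Banach algebra, and $\gr\,D_r=(\gr\,\Q_3)[\xi_1,\xi_2,\xi_3]$ (Theorem 4.5 in [ScT]).
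\end{itemize}

\noindent Let $M$ and $M_r$ be the quotients of $\Z_3[[K_1]]$ and $D_r$ by the left ideals generated by $b_3$. Thus $M=\Z_3[[b_1,b_2]]$ is the module of integral measures on $Y_1$, the Dirac measure at $s$ being $(1+b_1)^{s_1}(1+b_2)^{s_2}$. Its completion is $M_r$. The graded modules of $M/3$ and $M_r$ are obtained by setting $\xi_3=0$.

\medskip

\noindent Conjugation by $W$ permutes the $\gamma_i^{\pm1}$, so it preserves both filtrations. The group $\Gamma$ acts on the span of the $\xi_i$ as the rotation group of the cube. The group $\Delta$ acts on $M$ and $M_r$, and on $\xi_1,\xi_2$ by signed permutations.

\subsection{The symbols of two Hecke operators}

Let $\ell\in\{5,7\}$. For $\alpha\in\cO(\ell)$, viewed as a rotation, there is a unique $\beta_\alpha\in\Gamma$ with $\beta_\alpha\alpha\in K_1$. Define elements of $\Z[K_1]$ by
$$
U_\ell={\sum}_{\alpha\in\cO^\times\backslash\cO(\ell)}[\beta_\alpha\alpha],\qquad X_1=U_5-6,\qquad X_2=U_5-U_7+2.
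$$
They are invariant under conjugation by $\Gamma$, which normalizes $\cO$. Now $\beta_\alpha\in\Gamma^0$ exactly when $\ell$ is a square mod $3$. So, writing $x_h=(x_{h,1},x_{h,2})$,
\begin{equation}\label{eigen}
(X_i\delta)(F_h)=x_{h,i}\,\delta(F_h)\qquad(\delta\in M,\ h\in\cF).
\end{equation}

\begin{lem}
Both in $\F_3[[K_1]]$ and in $D_r$, the symbols of $X_1$ and $X_2$ are forms of degree $2$ and $4$ over $\F_3$. Their restrictions to $\xi_3=0$ are $\xi_1^2+\xi_2^2$ and $\xi_1^2\xi_2^2$.
\end{lem}

\noindent {\it Proof}. We compute the $\Delta$-invariant measures $U_\ell\delta_e$, where $\delta_e$ is the Dirac measure at $e$. Note that a $W$-orbit meets $Y_1$ in a single $\Delta$-orbit.

For $\ell=5$ the six cosets are represented by $1\pm2\bi$, $1\pm2\bj$, $1\pm2\bk$. Two of them fix $e$, and four send it to the $W$-orbit of $(3,0,-4)/5\in Y_1$. For $\ell=7$, the vector $\alpha\bk\bar\alpha$ is integral of length $7$. It does not lie on a coordinate axis, since otherwise a unit multiple of $\alpha$ would be an element of $\Z[\bk]$ of norm $7$. So all eight cosets send $e$ to the $W$-orbit of $(3,6,-2)/7\in Y_1$. By (\ref{coord}), these two points have $s\equiv(2,0)$ and $s\equiv(4,-1)$ (mod $9$).

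Work in $M/3$, modulo terms of degree $\geq5$. There a Dirac measure depends only on $s$ mod $9$. Put $\zeta_i=b_i^2/(2+2b_i)$ and $c_a(\zeta_i)=\frac12((1+b_i)^a+(1+b_i)^{-a})$. Then
$$
c_1=1+\zeta,\qquad c_2=1+4\zeta+2\zeta^2,\qquad c_4=1+16\zeta+40\zeta^2+\cdots,
$$
and therefore
\begin{align*}
(U_5-6)\delta_e&\equiv2c_2(\zeta_1)+2c_2(\zeta_2)-4\\
&\equiv2(\zeta_1+\zeta_2)+\zeta_1^2+\zeta_2^2,\\
(U_7-8)\delta_e&\equiv4c_4(\zeta_1)c_1(\zeta_2)+4c_1(\zeta_1)c_4(\zeta_2)-8\\
&\equiv2(\zeta_1+\zeta_2)+\zeta_1^2+\zeta_2^2+2\zeta_1\zeta_2.
\end{align*}
So $X_1\delta_e$ and $X_2\delta_e$ have symbols $\xi_1^2+\xi_2^2$ and $\xi_1^2\xi_2^2$.

The symbol of $X_i$ mod $3$ is a $\Gamma$-invariant form of positive degree. There are no such forms in degree $1$ or $3$. In degree $2$ there are only the multiples of $\xi_1^2+\xi_2^2+\xi_3^2$, which is nonzero on $\xi_3=0$. This proves the claim mod $3$. Terms of $X_i$ whose coefficient is divisible by $3$ have norm at most $1/3=r^5$, so the symbols in $D_r$ are the same. $\square$

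\subsection{Distributions and analytic functions}

Fix a type $\eta$. For the action of $\Delta$, the $\eta$-part of $\F_3[\xi_1,\xi_2]$ is free over $\F_3[\xi_1^2+\xi_2^2,\xi_1^2\xi_2^2]$ on one of the four forms
$$
1,\qquad\xi_1\xi_2,\qquad\xi_1^2-\xi_2^2,\qquad\xi_1\xi_2(\xi_1^2-\xi_2^2).
$$
Substitute $b_i$ for $\xi_i$ in this form, and project to the $\eta$-part. This gives a finitely supported measure $\delta_\eta\in M^\eta$.

\medskip

\noindent Let $\X$ be the closed bidisc $|x_1|\leq r^2$, $|x_2|\leq r^4$ over $\C_3$. Let $\cA$ be the Banach space of $\C_3$-valued functions on $Y$ which are rigid analytic on each disc of radius $1/9$, with the supremum norm over these rigid discs.

\begin{thm}
We have $\delta_\eta(F_h)\neq0$ for all $h\in\cF_\eta$. Scale $F_h$ so that $\delta_\eta(F_h)=1$.
\begin{itemize}
\item[(a)] For each $y\in Y$ there is a series $Q_y\in\Z_3[[x_1,x_2]]$ with $F_h(y)=Q_y(x_h)$ for all $h\in\cF_\eta$. In particular $h\mapsto x_h$ is injective on $\cF_\eta$.
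\item[(b)] If $h\in\cF_\eta$ has level $2$, then $x_h\in\X$.
\item[(c)] For each continuous linear form $\mu$ on $\cA$ there is a rigid analytic function $\cL_\mu$ on $\X$ with $\cL_\mu(x_h)=\mu(F_h)$ for all $h\in\cF_\eta$ of level $2$.
\end{itemize}
\end{thm}

\noindent {\it Proof}. Since $\#\Delta$ is prime to $3$, taking $\eta$-parts commutes with reduction and with $\gr$. By Lemma 2, the symbols of the measures $\delta_{ab}=X_1^aX_2^b\delta_\eta$ form a basis of $\gr(M^\eta/3)$, and of $\gr\,M_r^\eta$. Both filtrations are discrete and complete, so successive approximation applies. It shows that the $\delta_{ab}$ are an orthogonal basis of $M_r^\eta$, with norms $r^{2a+4b}\|\delta_\eta\|$. It also shows, first mod $3$ and then $3$-adically, that every element of $M^\eta$ is a weakly convergent sum $\sum q_{ab}\delta_{ab}$ with $q_{ab}\in\Z_3$.

Apply the last statement to the $\eta$-part of the Dirac measure at $y\in Y_1$. By (\ref{eigen}) we get $F_h(y)=Q_y(x_h)\delta_\eta(F_h)$, the series being convergent. This extends to all $y\in Y$ using $W$. Since $F_h\neq0$, the first claim and (a) follow.

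If $h$ has level $2$, then $F_h$ is a polynomial. It is thus analytic in $s$ on the closed unit bidisc. By Amice's theorem [Ami], its Mahler coefficients are $O(|n_1!\,n_2!|)$, and hence $O(r^{n_1+n_2})$. So integration against $F_h$ extends to a continuous linear form on $M_r\hat\otimes\C_3$. By density, this form factors through the $\eta$-part. Evaluating it on $\delta_{ab}$ gives $|x_{h,1}^ax_{h,2}^b|=O(r^{2a+4b})$, which is (b).

For (c), and $G\in\cA$ supported on $Y_1$, put $\mu'(G)=\frac18\sum_{\beta\in W}\eta(\beta)\mu(\beta G)$. Then $\mu'(1_{Y_1}F_h)=\mu(F_h)$. Again by [Ami], the norm of $\binom{s_1}{n_1}\binom{s_2}{n_2}$ in $\cA$ is
$$
\big|\lfloor n_1/3\rfloor!\,\lfloor n_2/3\rfloor!\big|^{-1}\leq3^{(n_1+n_2)/6}.
$$
As $3^{1/6}r<1$, the series $\sum\mu'\big(\binom{s_1}{n_1}\binom{s_2}{n_2}\big)b_1^{n_1}b_2^{n_2}$ lies in $M_r\hat\otimes\C_3$. Its value on $F_h$ is $\mu(F_h)$, because the Mahler series of $F_h$ converges in $\cA$. Write its $\eta$-part as $\sum l_{ab}\delta_{ab}$, with $|l_{ab}|r^{2a+4b}\to0$. We may take $\cL_\mu=\sum l_{ab}x_1^ax_2^b$. $\square$

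\section{Distributions with bounded projections}

A measure on Euclidean space is determined by its projections to lines, by the theorem of Cram\'er and Wold. We need a quantitative statement of this kind on $Y$. For $\varphi\in\cQ$ and $\rho\geq0$, put $\|\varphi\|_\rho=\max_{i\leq\rho}\sup_{\cZ}|\varphi^{(i)}|$.

\begin{prop}
Let $\mu$ be a linear form on $\cP$. Suppose there are $C$ and $\rho$ with
$$
|\mu(\varphi(y\cdot\bullet))|\leq C\|\varphi\|_\rho\qquad\text{for all }y\in Y,\ \varphi\in\cQ.
$$
Then some continuous linear form on $\cA$ agrees with $\mu$ on $\C_3[\Sph]$.
\end{prop}

\noindent {\it Proof}. Put $c=3^{8\rho}C$. Let $V\subset Y$ be a ball of radius $3^{-4}$, and let $\|\cdot\|$ be the supremum norm on the rigid disc of radius $1/9$ containing it. We claim that
\begin{equation}\label{ball}
|\mu(1_VP)|\leq c\|P\|\qquad\text{for all }P\in\C_3[\Sph].
\end{equation}
This suffices. Indeed, summing over $V$ bounds $\mu$ on the functions which are polynomial on each disc of radius $1/9$, and these are dense in $\cA$.

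The hypothesis is $K$-invariant, so we may assume $e\in V$. Use the stereographic coordinates $z=(v_1+iv_2)/(1+v_3)$ and $\bar z=(v_1-iv_2)/(1+v_3)$. Then $V$ is given by $z\in81\Z_3[i]$, and the rigid disc by $|z|,|\bar z|\leq1/9$. Put
$$
P_{ab}=z^a\bar z^b/(1+z\bar z)^{\max(a,b)}.
$$
For $a\geq b$ this equals $2^{-a}(v_1+iv_2)^{a-b}(1-v_3)^b$, and similarly for $a\leq b$. So the $P_{ab}$ are a basis of $\C_3[\Sph]$. Since $|z\bar z|<1$ on the disc, they are also an orthogonal basis of its affinoid algebra, with $\|P_{ab}\|=9^{-a-b}$. It is enough to prove (\ref{ball}) for them.

Let $\varphi_j(x)=((1-x)/2)^j$ for $|1-x|\leq3^{-8}$, and $\varphi_j(x)=0$ otherwise. Then $\|\varphi_j\|_\rho\leq3^{8\rho-8j}$. If $y\in V$ has coordinate $z_0$, then Lemma 1 and the formula for chordal distance give
$$
\varphi_j(y\cdot v)=1_V(v)\,\frac{(z-z_0)^j(\bar z-\bar z_0)^j}{(1+z\bar z)^j(1+z_0\bar z_0)^j}.
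$$
As $1+z_0\bar z_0$ is a unit, the expression
$$
\sum_{0\leq a,b\leq j}\binom ja\binom jb(-z_0)^{j-a}(-\bar z_0)^{j-b}\,\mu\Big(1_V\frac{z^a\bar z^b}{(1+z\bar z)^j}\Big)
$$
is at most $3^{-8j}c$ in absolute value, for all $z_0=81(t_1+it_2)$ with $t_1,t_2\in\Z_3$. It is a polynomial in $(t_1,t_2)$ of degree at most $2j$. Its Mahler coefficients obey the same bound, and $|n!|^{-1}\leq3^{n/2}$. So its Gauss norm is at most $3^{-7j}c$. The Gauss norm is unchanged if we use the variables $t_1\pm it_2$ instead.

Now take $j=\max(a,b)$, and look at the term indexed by $(a,b)$. One binomial coefficient is $1$, and the other has absolute value at least $3^{-j}$. Hence
$$
|\mu(1_VP_{ab})|\leq3^{j}\cdot3^{4(2j-a-b)}\cdot3^{-7j}c=3^{2j-4(a+b)}c\leq9^{-a-b}c,
$$
as required. $\square$

\section{Trilinear forms at $3$}

Let $\pi_1$ and $\pi_2$ be the unitary cuspidal representations generated by $f$ and $g$. Put $\Pi_\ell=\pi_{1,\ell}\otimes\pi_{2,\ell}$, with the diagonal action of $\GL_2(\Q_\ell)$. The center acts trivially. This section is where we exploit the condition $a_3=0$.

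\subsection{Weil representations}

Fix an additive character $\psi$ of $\Q_3$ with kernel $\Z_3$. Let $(V,Q)$ be a quadratic space over $\Q_3$ of even dimension. Let $\cS(V)$ be the space of functions $\Phi(x,t)$ on $V\times\Q_3^\times$ which are Schwartz in $x$, and invariant in $t$ under some open subgroup. As in Section 2.1 of [YZZ], the group $\SL_2(\Q_3)$ acts on $\Phi(\cdot,t)$ by the Weil representation of $(V,tQ)$, and this extends to $\GL_2(\Q_3)$. In particular,
$$
\begin{pmatrix}1&b\\0&1\end{pmatrix}\Phi(x,t)=\psi(btQ(x))\Phi(x,t),\qquad\begin{pmatrix}1&0\\0&a\end{pmatrix}\Phi(x,t)=|a|_3^{-\frac{\dim V}4}\Phi(x,t/a).
$$
A similitude $\beta$ with multiplier $m$ acts by $\Phi(\beta^{-1}x,mt)$. The two actions commute.

\medskip

\noindent For $c\in\{1,3\}$, let $B_c=E\oplus Ej_c$ be the quaternion algebra with $j_c^2=-c$. Its norm is $N(a+bj_c)=Na+cNb$. Thus $B_1=B\otimes\Q_3$ is split, and $B_3$ is the division algebra. The group $B_c^\times\times B_c^\times$ acts on $B_c$ by similitudes. Let $\pi$ be the component at $3$ of a cuspidal representation of $\PGL_2(\A)$. Let $\pi^{(c)}$ be its transfer to $B_c^\times$, or zero if there is none. We use the following results.

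\begin{itemize}
\item[(a)] The space $\pi_0=\cS(E)^{E^\times}$ is the irreducible unramified principal series with Satake parameters $\{1,-1\}$ (Theorem 4.6 in [JL]).
\item[(b)] The compactly supported functions in $\cS(B_c)$ map equivariantly onto $\pi\boxtimes\pi^{(c)}\boxtimes\pi^{(c)}$ (the Shimizu lift; see [Shi], and Section 2.2 of [YZZ]).
\item[(c)] The space $(\pi^{(c)})^{E^\times}$ is a line for one value of $c$, and zero for the other ([Tun], [Sai]).
\item[(d)] $\dim\Hom_{\GL_2(\Q_3)}(\pi_0\otimes\pi_0,\pi)\leq1$ (Theorem 1.1 in [Pra]).
\end{itemize}

\subsection{Vectors which detect a $K$-type}

Let $v^\circ\in\Pi_3$ be the tensor product of the spherical vectors. In the Kirillov models it is a function of $(m,n)\in\Q_3^\times\times\Q_3^\times$. Since $a_3(f)=a_3(g)=0$, it is supported where both valuations are even and non-negative. Extend $\varphi_\sigma$ in any way to a locally constant function on $\Z_3$, and put
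$$
\theta_\sigma(m,n)=1_{\Z_3^\times}(m+n)\,\varphi_\sigma\Big(\frac{n-m}{n+m}\Big)\qquad(m,n\in\Z_3).
$$
This is locally constant on $\Z_3^2$, so it is a finite linear combination of characters $\psi(am+bn)$. Hence $v_\sigma=\theta_\sigma v^\circ$ lies in $\Pi_3$: it is the corresponding combination of translates of $v^\circ$ by pairs of upper unipotent matrices. The vector $v_\sigma$ is fixed by the diagonal action of $\mathrm{diag}(\Z_3^\times,1)$.

\begin{prop}
Let $\pi$ be as above, and let $\Lambda:\Pi_3\to\pi$ be equivariant. If $\Lambda(v_\sigma)\neq0$, then $\pi^H$ is a line, and it lies in the $K$-type $\sigma$.
\end{prop}

\noindent {\it Proof}. The Satake parameters of $\pi_{i,3}$ are $\pm\alpha_i$, where $(\alpha_1\alpha_2)^2=1$. So $\pi_{1,3}$ and $\pi_{2,3}$ are twists of $\pi_0$ by mutually inverse unramified characters. This identifies $\Pi_3$ with $\pi_0\otimes\pi_0$, compatibly with the spherical vectors and with the unipotent matrices in each factor. Define equivariant maps
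$$
p_c:\pi_0\otimes\pi_0\to\cS(B_c),\qquad p_c(\Phi_1\otimes\Phi_2)(a+bj_c,t)=\Phi_1(b,ct)\Phi_2(a,t).
$$
By Hilbert 90, $E^\times\times E^\times$ acts on $E\oplus Ej_c$ through the group of all pairs of scalars of equal norm. An invariant function is thus the same as a pair of Schwartz functions, at $t=1$ and $t=3$, each invariant under the norm one group in both variables. So the image of $p_c$ is $\cS(B_c)^{E^\times\times E^\times}$.

The map in (b) factors through the coinvariants of the center. Integration over $\Q_3^\times$ identifies these with the functions in $\cS(B_c)$ invariant under the center. Since $E^\times/\Q_3^\times$ is compact, we obtain a surjection
$$
\pi_0\otimes\pi_0\overset{p_c}{\longrightarrow}\cS(B_c)^{E^\times\times E^\times}\longrightarrow\pi\otimes(\pi^{(c)})^{E^\times}\otimes(\pi^{(c)})^{E^\times}.
$$
For the value of $c$ given by (c), the target is $\pi$. By (d), $\Lambda$ is a multiple of this surjection.

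The spherical vector of $\pi_0$ is the characteristic function of the set of $(a,t)$ such that $t$ has even valuation and $tNa\in\Z_3$. Unipotent matrices preserve supports, so $p_3(v_\sigma)=0$. Therefore $c=1$, and $\pi^H$ is a line. The function $p_1(v_\sigma)$ is invariant under the center, and vanishes if $t$ has odd valuation. For $t\in\Z_3^\times$ and $\alpha=a+bj_1$, it is
$$
p_1(v_\sigma)(\alpha,t)=1_{\cO_3^\times}(\alpha)\,\varphi_\sigma\Big(\frac{Na-Nb}{Na+Nb}\Big)=1_{\cO_3^\times}(\alpha)\,\varphi_\sigma\big((\alpha e\alpha^{-1})\cdot e\big).
$$
Its left translates by $\cO_3^\times$ span a copy of $\sigma$. Its image can be nonzero only if $\pi^H$ lies in the $K$-type $\sigma$. $\square$

\section{Rankin-Cohen brackets}

\subsection{Fourier coefficients}

Let $\Pi=\otimes'_\ell\Pi_\ell$. We realize it as the span of the tensors $\phi_1\otimes\phi_2$, where $\phi_i\in\pi_i$ is holomorphic of weight $k$. For $j\geq0$, the Rankin-Cohen bracket [Coh] is a $\GL_2(\A_f)$-equivariant map $\Psi\mapsto[\Psi]_j$ from $\Pi$ to the holomorphic cusp forms on $\PGL_2(\A)$ of weight $2k+2j$. It is a linear combination of products $R^a\phi_1\cdot R^{j-a}\phi_2$, where $R$ is the raising operator.

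\medskip

\noindent An element $\Psi\in\Pi$ gives a classical cusp form in two variables,
$$
{\sum}_{m,n>0}A(m,n)\,e^{2\pi i(mz_1+nz_2)}.
$$
The numbers $A(m,n)$ are $3$-adically bounded, since the cusp forms on any principal congruence subgroup have a basis with integral Fourier coefficients. Put $J=j+k-1$, so that the bracket has weight $2J+2$. The Jacobi polynomial of degree $j$ and parameters $(k-1,k-1)$ is a nonzero multiple of the derivative $P_J^{(k-1)}$. So the bracket, suitably normalized, has the expansion
\begin{equation}\label{RC}
[\Psi]_j={\sum}_u\Big(u^j{\sum}_{m+n=u}A(m,n)\,P_J^{(k-1)}\Big(\frac{n-m}u\Big)\Big)q^u.
\end{equation}

\noindent Let $\Sigma$ consist of $2$ and the primes dividing the levels of $f$ and $g$. Let $I\subset\GL_2(\Z_2)$ be the Iwahori subgroup, and let $\mathrm{w}_2=\left(\begin{smallmatrix}0&1\\2&0\end{smallmatrix}\right)\in\GL_2(\Q_2)$.

\begin{df}
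Let $w=\pm1$. A test vector of sign $w$ is an element $\Psi\in\Pi$ which is the product of the spherical vectors outside $\Sigma$, is fixed by $I$ and by $\GL_2(\Z_\ell)$ for all odd $\ell\in\Sigma$, and satisfies $\mathrm{w}_2\Psi=w\Psi$.
\end{df}

\noindent Fix a test vector $\Psi$. For $u\geq1$ prime to $6$, and $\varphi\in\cQ$, consider the finite sum
$$
\nu_u(\varphi)=u^{1-k}{\sum}_{m+n=u}A(m,n)\,\varphi^{(k-1)}\Big(\frac{n-m}u\Big).
$$
If $A(m,n)\neq0$, then $m$ and $n$ have even non-negative valuation at $3$. So $x=(n-m)/u$ lies in $\cZ$, as $1-x^2=4mn/u^2$. Hence $\nu_u$ is well-defined, and
\begin{equation}\label{bound}
|\nu_u(\varphi)|\leq C_\Psi\|\varphi\|_{k-1},
\end{equation}
where $C_\Psi$ is independent of $u$ and $\varphi$. Let $\cF^{old}$ be the set of newforms of trivial character whose level is a power of $3$, including level one.

\begin{prop}
There are unique numbers $c_h$ and $c'_{h,\tau}$ such that, for all $\tau$ and all $u$ prime to $6$,
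$$
\nu_u(\omega_\tau)=\sum_{h\in\cF,\ \tau(h)=\tau}c_h\lambda_h(u)+\sum_{h\in\cF^{old}}c'_{h,\tau}\lambda_h(u),
$$
both sums being finite. Moreover:
\begin{itemize}
\item[(a)] If $c_h\neq0$, then $w_h=w$ and $L(\frac12,f\times g\times h)\neq0$.
\item[(b)] If $h\in\cN_{2k+2j}$ is not orthogonal to $[\Psi]_j$, then $c_h\neq0$.
\end{itemize}
\end{prop}

\noindent {\it Proof}. Uniqueness is the linear independence of the $\lambda_h$. Let $\tau=(\sigma,J)$. If $J<k-1$, the left side is zero. Otherwise put $j=J-k+1$, and let $\Psi_\sigma$ be obtained from $\Psi$ by replacing $v^\circ$ with $v_\sigma$. This multiplies $A(m,n)$ by $\theta_\sigma(m,n)$. By (\ref{RC}), the $u$-th coefficient of $(2J+1)[\Psi_\sigma]_j$ is $u^J\nu_u(\omega_\tau)$.

Decompose $[\Psi_\sigma]_j$ into its components in the representations $\pi_h$ of weight $2J+2$. A nonzero component is spherical outside $6$, and fixed by $\mathrm{diag}(\Z_\ell^\times,1)$ for $\ell=2,3$. So its $u$-th coefficient, for $u$ prime to $6$, is a constant times $a_u(h)$. The component is also fixed by $I$. Hence either $h\in\cF^{old}$, or $h$ has level $2\cdot3^n$ and $w_h=w$. In the second case, fixing the vectors away from $3$ gives a map $\Pi_3\to\pi_{h,3}$ which does not kill $v_\sigma$. By Proposition 3, we have $h\in\cF$ and $\tau(h)=\tau$. This proves the formula.

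If $c_h\neq0$, the integral over $\PGL_2(\Q)\backslash\PGL_2(\A)$ is a nonzero trilinear form on $\pi_1\times\pi_2\times\pi_h$. By [HK] and Theorem 1.1 of [Ich], this forces the central value to be nonzero. For (b), take $\sigma$ trivial. Then $[\Psi]_j$ is a form on $\Gamma_0(2)$, with the same coefficients prime to $6$ as $[\Psi_\sigma]_j$. $\square$

\subsection{Removing the oldforms}

Consider functions from $\cF\cup\cF^{old}$ to $\C_3$, with the topology of pointwise convergence. Let $\T$ be the closure of the $\Z_3$-span of the functions $h\mapsto\lambda_h(u)$, for $u$ prime to $6$. It is a ring, by the Hecke relations. For any finitely supported family of numbers $(d_h)$, the ultrametric inequality gives
\begin{equation}\label{ultra}
\Big|{\sum}_hd_h\,t(h)\Big|\leq{\sup}_u\Big|{\sum}_hd_h\lambda_h(u)\Big|\qquad(t\in\T).
\end{equation}

\begin{lem}
For each $h_0\in\cF$, some $t_0\in\T$ vanishes on $\cF^{old}$ and not at $h_0$.
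\end{lem}

\noindent {\it Proof}. Let $\rho_h$ be the $3$-adic Galois representation of $h$, twisted by a power of the cyclotomic character so that its Frobenius traces are the $\lambda_h(\ell)$. It is absolutely irreducible and unramified outside $6$. It is ramified at $2$ exactly when $h$ has even level [Car]. By Chebotarev, the function $h\mapsto\mathrm{tr}\,\rho_h(\gamma)$ lies in $\T$ for every $\gamma\in\mathrm{Gal}(\bar\Q|\Q)$.

Choose $\gamma_0$ in an inertia group at $2$ with $\rho_{h_0}(\gamma_0)\neq1$. The image of $\rho_{h_0}$ spans the matrix algebra, so $\mathrm{tr}((\rho_{h_0}(\gamma_0)-1)\rho_{h_0}(\gamma))\neq0$ for some $\gamma$. Take $t_0(h)=\mathrm{tr}\,\rho_h(\gamma_0\gamma)-\mathrm{tr}\,\rho_h(\gamma)$. $\square$

\subsection{Interpolation of the periods}

\begin{thm}
Let $\Psi$ be a test vector of sign $w$, and let $\eta$ be a type with $\eta(\varrho)=-w$. Suppose $t_0\in\T$ vanishes on $\cF^{old}$. Then there is a rigid analytic function $\cL$ on $\X$ such that
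$$
\cL(x_h)=t_0(h)\,c_h\,\langle F_h,F_h\rangle
$$
for all $h\in\cF_\eta$ of level $2$.
\end{thm}

\noindent {\it Proof}. Define a linear form on $\cP$ by
$$
\mu(F)={\sum}_{h\in\cF_\eta}t_0(h)\,c_h\,\langle F,F_h\rangle.
$$
The sum is finite for each $F$. By Theorem 1(c), it suffices to check the hypothesis of Proposition 2. Let $y\in Y$ and $\varphi=\sum_\tau d_\tau\omega_\tau\in\cQ$. By (\ref{repro}) and Theorem 1(a),
\begin{equation}\label{proj}
\mu(\varphi(y\cdot\bullet))={\sum}_{h\in\cF_\eta}d_{\tau(h)}\,c_h\,t_0(h)\,Q_y(x_h).
\end{equation}
Put $\varphi_\eta(x)=\frac12(\varphi(x)+\eta(-1)\varphi(-x))$. This keeps exactly those $\omega_\tau$ for which $-1$ acts on $\cP_\tau$ by $\eta(-1)$. A type is determined by its values at $-1$ and $\varrho$. So Proposition 4 gives
$$
\nu_u(\varphi_\eta)={\sum}_{h\in\cF_\eta}d_{\tau(h)}\,c_h\,\lambda_h(u)+(\text{a finite sum over }\cF^{old}).
$$
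On $\cF_\eta$ the sign $w_h$ is constant, so both coordinates of $x_h$ are restrictions of elements of $\T$. Multiplying the truncations of $Q_y(x_h)$ by $t_0$, we obtain elements of $\T$ which vanish on $\cF^{old}$. Apply (\ref{ultra}) to them, and pass to the limit. Together with (\ref{proj}) and (\ref{bound}), this yields
$$
|\mu(\varphi(y\cdot\bullet))|\leq{\sup}_u|\nu_u(\varphi_\eta)|\leq C_\Psi\|\varphi\|_{k-1},
$$
as required. $\square$

\medskip

\noindent {\it Remark}. The statement concerns level $2$ only. The proof needs forms ramified at $3$ as well, since the functions $\varphi_j$ in Section 4 are not polynomials.

\section{Non-vanishing}

\subsection{Root numbers}

Let $\St_w$ be the unramified twist of the Steinberg representation of $\PGL_2(\Q_2)$ with Atkin-Lehner sign $w$. Let $h\in\cN_\kappa$ with $\kappa\geq2k$. By [Pra], a local root number of $f\times g\times h$ is $+1$ exactly when there is a nonzero invariant trilinear form on the three local representations of $\GL_2$. This holds whenever one of them is a principal series, and so at every odd prime. It holds at infinity, as $\kappa\geq2k$. Hence $\varepsilon(f\times g\times h)=+1$ if and only if $w=w_h$ satisfies
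\begin{equation}\label{sign}
\Hom_{\GL_2(\Q_2)}(\Pi_2,\St_w)\neq0.
\end{equation}
If $f$ or $g$ has odd level, both signs $w$ satisfy (\ref{sign}).

\subsection{One nonzero period of each type}

The following is a weak containment argument, of the kind used by Burger and Sarnak [BS]. In this subsection all norms are Hilbert space norms, and $\PGL_2(\Q)\backslash\PGL_2(\A)$ has volume one.

\begin{prop}
Suppose $w$ satisfies (\ref{sign}). Then there are a test vector $\Psi$ of sign $w$, an integer $j\geq0$, and a newform $h_0\in\cN_{2k+2j}$ which is not orthogonal to $[\Psi]_j$. If $g$ is not a twist of $f$, the parity of $j$ can be prescribed.
\end{prop}

\noindent {\it Proof}. Put $d=0$ for the first claim. For the second, let $d=\pm1$ be the prescribed value of $(-1)^j$. Call $j$ {\it allowed} if $d=0$ or $(-1)^j=d$. For $a\in\SL_2(\R)$, acting by right translation, define a $\GL_2(\A_f)$-equivariant map
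$$
m_a:\Pi\to L^2(\PGL_2(\Q)\backslash\PGL_2(\A)),\qquad m_a(\phi_1\otimes\phi_2)=\phi_1\cdot a\phi_2+d\,(a\phi_1)\cdot\phi_2.
$$

\noindent {\it Step 1: $m_a\Psi$ lies in the closed span of the $R^i[\Psi]_j$ with $j$ allowed.} We have an $L^2$-convergent expansion $a\phi_i=\sum_nc_n(a)R^n\phi_i$. The coefficients are the same for $i=1,2$, because the weights are equal. As cusp forms are bounded, it is enough to consider $\phi_1R^n\phi_2+d(R^n\phi_1)\phi_2$. The tensor square of the module of lowest weight $k$ is the direct sum of the modules of lowest weight $2k+2j$. Their lowest vectors give the brackets, and the flip acts on the $j$-th summand by $(-1)^j$. The claim follows.

\medskip

\noindent {\it Step 2: $\|m_a\Psi\|^2\to(1+d^2)\|\Psi\|^2$ as $a\to\infty$, for all $\Psi\in\Pi$.} Expanding the square gives integrals of two shapes,
$$
\int\phi_1\bar\phi_1'\cdot a(\phi_2\bar\phi_2'),\qquad\int\phi_1\bar\phi_2'\cdot a(\phi_2\bar\phi_1'),
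$$
and the same with the indices exchanged. By the Howe-Moore theorem [HM], in the limit each factor may be replaced by its projection to the $\SL_2(\R)$-fixed vectors. By strong approximation, these vectors are spanned by characters of the determinant. As $\pi_i$ has no self-twist, $\phi_i\bar\phi_i'$ projects to the constant $\int\phi_i\bar\phi_i'$. The second shape occurs only if $d\neq0$. Then $\pi_2$ is not a twist of $\pi_1$, so $\phi_2\bar\phi_1'$ projects to zero.

\medskip

\noindent {\it Step 3: An inequality for oldforms.} Let $p_0$ denote averaging over $\GL_2(\Z_2)$. Consider a tempered unramified representation of $\PGL_2(\Q_2)$, with unit spherical vector $v_0$. The inner product $c$ of $v_0$ and $\mathrm{w}_2v_0$ is real, and lies between $-2\sqrt2/3$ and $2\sqrt2/3$. The $I$-fixed vectors of sign $w$ are the multiples of $v=v_0+w\,\mathrm{w}_2v_0$. We have $p_0v=(1+wc)v_0$ and $\|v\|^2=2(1+wc)$. Hence
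\begin{equation}\label{gap}
\|p_0v\|^2\geq\vartheta\|v\|^2,\qquad\vartheta=\tfrac12(1-2\sqrt2/3)>0.
\end{equation}

\noindent Suppose the proposition is false. Then $[\Psi]_j$ is an oldform, for every test vector of sign $w$ and every allowed $j$. By Step 1 and Deligne's bound, (\ref{gap}) holds for $v=m_a\Psi$. Applying Step 2 to $\Psi$ and $p_0\Psi$, we see that it holds for $v=\Psi$.

For odd $\ell\in\Sigma$, the space $\Pi_\ell$ has a nonzero $\GL_2(\Z_\ell)$-fixed vector, since by [Pra] it maps onto an unramified principal series. Fix such vectors, and vary the component at $2$. It follows that (\ref{gap}) holds for all $I$-fixed vectors of sign $w$ in $\Pi_2$, and therefore in its Hilbert completion.

On the other hand, $\pi_{1,2}$ and $\pi_{2,2}$ are tempered. For tempered representations, the existence of an invariant trilinear form implies that the integral over $\PGL_2(\Q_2)$ of a product of three matrix coefficients is not identically zero (Theorem 6.4.1 in [SV]). So (\ref{sign}) shows that some matrix coefficient of $\Pi_2$ is not orthogonal to those of $\St_w$. All these coefficients are square-integrable. By the orthogonality relations, $\St_w$ embeds in the completion of $\Pi_2$. Its $I$-fixed vector has sign $w$ and is killed by $p_0$. This contradicts (\ref{gap}). $\square$

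\subsection{Proofs of the main theorems}

{\it Proof of Theorem C}. First suppose $g$ is not a twist of $f$. Let $\eta$ be a type with root number $+1$, so that $w=-\eta(\varrho)$ satisfies (\ref{sign}). Apply Proposition 5, with $(-1)^{j+k-1}=\eta(-1)$. By Proposition 4 we get a test vector $\Psi$, and a form $h_0\in\cF_\eta$ of level $2$ with $c_{h_0}\neq0$. Choose $t_0$ by Lemma 3, and let $\cL$ be the function of Theorem 2. Then $\cL(x_{h_0})\neq0$. If the central value for $h$ vanishes, then $c_h=0$ by Proposition 4(a), and so $\cL(x_h)=0$.

In the setting of Theorem B, take $g=\bar f$. Then
$$
L(s,f\times g\times h)=L(s,\Ad f\times h)\,L(s,h),
$$
and both factors are entire. For $\kappa\geq2k$ the left side has root number $+1$, so $\varepsilon(\Ad f\times h)=\varepsilon(h)=(-1)^{\kappa/2}w_h$. Thus, for each $w$, exactly one type has root number $+1$. Propositions 5 and 4 give a form $h_0$ of sign $w$ with $c_{h_0}\neq0$. Then $L(\frac12,h_0)\neq0$, so $h_0$ has that type. We conclude as before. $\square$

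\medskip

\noindent {\it Proof of Theorems A and B}. Fix a type $\eta$ with root number $+1$, and let $\cL\neq0$ be given by Theorem C. Let $\Omega$ be the Laplacian of $\Sph$, normalized to act by $J(J+1)$ on harmonic polynomials of degree $J$. The linear form $F\mapsto\delta_\eta(\Omega F)$ is a finite combination of derivatives at points, so it is continuous on $\cA$. By Theorem 1(c), there is a rigid analytic function $\cC$ on $\X$ with $\cC(x_h)=J(J+1)$ for all $h\in\cN_{2J+2}$ of type $\eta$.

By Theorem 1(a) and (b), the exceptional forms of type $\eta$ and weight $2J+2$ inject into the set
$$
\{x\in\X:\ \cL(x)=0,\ \cC(x)=J(J+1)\}.
$$
By Lemma 4 below, its size is bounded for all but finitely many $J$. The remaining weights, and those below $2k$, contain only finitely many forms. Enlarging the constant and summing over the types finishes the proof. $\square$

\appendix
\section{Appendix: Counting zeros on a bidisc}

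We include a proof of the elementary fact used in the last step.

\begin{lem}
Let $\cL\neq0$ and $\cC$ be rigid analytic functions on $\X$. There is a constant $C$ such that, for all but finitely many $c\in\Z_3$, the equations $\cL=0$ and $\cC=c$ have at most $C$ common solutions.
\end{lem}

\noindent {\it Proof}. The radii of $\X$ lie in $|\C_3^\times|$, so $\cO(\X)$ is a Tate algebra in two variables. It is factorial, and we may assume $\cL$ is irreducible. Then $S=\cO(\X)/(\cL)$ is a domain of dimension one. If $\cC$ is constant in $S$, there are no solutions except for at most one $c$. Suppose it is not constant.

By Noether normalization, $S$ is finite over a subalgebra $\C_3\langle z\rangle$. This is a principal ideal domain, so $S$ is free over it, of rank $n$ say. The minimal polynomial $P(z,X)$ of $\cC$ lies in $\C_3\langle z\rangle[X]$. It is irreducible and different from $X-c$, so $P(z,c)\neq0$ for every $c\in\Z_3$. The number of zeros of $P(z,c)$ in the closed unit disc is at most its Weierstrass degree. This degree is locally constant in $c$, hence bounded on the compact set $\Z_3$. Every solution lies above such a zero, and there are at most $n$ points above each. $\square$

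\end{document}
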